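\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\val}{\mathsf{val}}
\newcommand{\dev}{\mathsf{dev}}
\newcommand{\Gap}{\mathsf{Gap}}
\newcommand{\PGap}{\mathsf{PGap}}
\newcommand{\SGap}{\mathsf{SGap}}
\newcommand{\Sign}{\mathtt{Sign}}
\newcommand{\Eval}{\mathtt{Eval}}
\newcommand{\Draw}{\mathtt{Draw}}
\newcommand{\Child}{\mathtt{Child}}
\newcommand{\Avg}{\mathtt{Avg}}
\newcommand{\Trial}{\mathtt{Trial}}
\newcommand{\Alive}{\mathtt{Alive}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

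\title{Streaming approximation in near-square-root space\\ for every approximable Boolean predicate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The basic linear program determines how well constraint satisfaction problems (CSPs) can be approximated in one pass and sublinear space. Fei, Minzer, and Wang proved that beating it in $p$ passes takes $\Omega(\sqrt n/p)$ space, and left open whether this is optimal. We show that the exponent $1/2$ is optimal for beating a random assignment, whenever polynomial time suffices for that task.

Let $f$ be any Boolean predicate that is not strongly approximation resistant by the criterion of Khot, Tulsiani, and Worah. For every $\delta>0$, we distinguish nearly satisfiable instances of $\mathsf{CSP}(f)$ from instances on which every assignment has nearly the random value, using $O(n^\delta)$ passes and $O(n^{1/2+\delta})$ space. No assumption is made on degrees or expansion, and the algorithm also runs in time $O(n^{1/2+\delta})$ given query access. This yields a classification for all $k$-partite Boolean CSPs and for all odd predicates. Either beating a random assignment is Unique Games hard, or the best product of passes and space is $O(\log n)$ or $n^{1/2+o(1)}$.
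\end{abstract}

\section{Introduction}

A predicate $f:\{\pm1\}^k\to\{0,1\}$ defines the problem $\mathsf{CSP}(f)$, in which each constraint applies $f$ to $k$ literals. A random assignment satisfies a fraction $\rho=\E f$ of the constraints in expectation. The first question about any model of computation is for which $f$ it can do better.

Write $\val_I(x)$ for the fraction of constraints of an instance $I$ that $x$ satisfies. Put $\val(I)=\max_x\val_I(x)$ and $\dev(I)=\max_x|\val_I(x)-\rho|$. The question has three standard forms.
\begin{itemize}
\item $\Gap(f,\eps)$: distinguish $\val(I)\ge1-\eps$ from $\val(I)\le\rho+\eps$.
\item $\PGap(f,\eps)$: the same problem on $k$-partite instances. Here the variables are split into $k$ parts, and the $i$-th variable of every constraint lies in the $i$-th part.
\item $\SGap(f,\eps)$: distinguish $\val(I)\ge1-\eps$ from $\dev(I)\le\eps$.
\end{itemize}
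If $f$ is \emph{odd}, meaning $f(-y)=1-f(y)$, then $\Gap$ and $\SGap$ are the same problem. Khot, Tulsiani, and Worah \cite{KTW14} characterized the complexity of $\SGap$. If $f$ has a \emph{vanishing measure} (Definition~\ref{def:van}), then $\SGap(f,\eps)$ is Unique Games hard for every $\eps>0$. Otherwise the basic semidefinite program (SDP) solves it for some $\eps>0$. The same holds for $\PGap$ with \emph{partite-vanishing} measures.

In the streaming setting, the constraints on $n$ variables arrive in an arbitrary order, and the algorithm has limited memory. For one pass and $o(n)$ space, the basic linear program (LP) is now known to give the right answer. Kapralov and Krachun \cite{KK19} proved the lower bound for Max-CUT. The matching ratio for Max-DICUT was reached in two passes by Velusamy \cite{Vel25}, and in one pass by Azarmehr, Behnezhad, Ferrante, and Saneian \cite{ABFS26}. For general CSPs, the algorithm is due to Azarmehr, Behnezhad, and Ferrante \cite{ABF26}, and the lower bound is in \cite{FMW26b,STV26}.

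With many passes the picture is incomplete. Fei, Minzer, and Wang \cite{FMW26a,FMW26b} showed that the LP value can be estimated in $O(\log n)$ space with $O(1)$ passes. They also showed that beating the LP with $p$ passes and space $S$ requires $pS=\Omega(\sqrt n)$. For predicates that support a pairwise independent distribution, they raised the bound to $pS=\Omega(n)$. They remark that it is unclear whether the $\sqrt n$ bound is optimal in general. The natural candidate for an algorithm is the SDP, but an SDP solution consists of $n$ vectors, and no general sublinear-space substitute for it was known. We give a substitute that is strong enough to decide approximation resistance.

\begin{theorem}[Main result]\label{thm:main}
Let $f$ be a Boolean predicate and let $\delta>0$.
\begin{enumerate}
\item If $f$ has no vanishing measure, then for some $\eps>0$ there is a randomized streaming algorithm for $\SGap(f,\eps)$ with $O(n^\delta)$ passes and $O(n^{1/2+\delta})$ space.
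\item If $f$ has no partite-vanishing measure, the same holds for $\PGap(f,\eps)$.
\end{enumerate}
Given query access to the instance (Section~\ref{sec:models}), both algorithms run in time $O(n^{1/2+\delta})$.
\end{theorem}

The theorem is unconditional. If Unique Games hard problems are not in $\mathsf{BPP}$, it says that for these two problems \emph{polynomial time is no more powerful than time $n^{1/2+\delta}$}. Together with the known lower bounds, it determines the streaming exponent.

\begin{corollary}\label{cor:class}
Let $\Pi$ be $\PGap$ for an arbitrary $f$, or $\Gap$ for an odd $f$. If $f$ has a measure of the corresponding vanishing type, then $\Pi(f,\eps)$ is Unique Games hard for every $\eps>0$. Otherwise, exactly one of the following holds.
\begin{enumerate}
\item[(a)] For some $\eps>0$, $\Pi(f,\eps)$ can be solved with $O(1)$ passes and $O(\log n)$ space.
\item[(b)] For every $\eps>0$, $\Pi(f,\eps)$ requires $pS=\Omega(\sqrt n)$. For every $\delta>0$, there is an $\eps>0$ for which $pS=O(n^{1/2+\delta})$ suffices.
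\end{enumerate}
\end{corollary}

For a large class of predicates, the classification is explicit and does not involve Unique Games. Call a distribution on $\{\pm1\}^k$ \emph{$t$-wise uniform} if all its marginals on $t$ coordinates are uniform.

\begin{corollary}\label{cor:tri}
Suppose that all Fourier coefficients of $f$ of degrees one and two are nonzero. This holds, for example, whenever $|f^{-1}(1)|$ is odd. Let $e(f)$ be the infimum of those $a$ for which $\PGap(f,\eps)$ can be solved with $pS=O(n^a)$ for some $\eps>0$. Then
\[
e(f)=\begin{cases}
0&\text{if $f^{-1}(1)$ supports no $1$-wise uniform distribution,}\\
1/2&\text{if it supports a $1$-wise but no $2$-wise uniform distribution,}\\
1&\text{if it supports a $2$-wise uniform distribution.}
\end{cases}
\]
\end{corollary}

Our results have three limits. They concern Boolean predicates with negations. For predicates that are not odd, on instances that are not partite, they concern $\SGap$ and not $\Gap$. Finally, we use $n^\delta$ passes, and we do not know whether polylogarithmically many suffice.

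\section*{Related work}
\paragraph*{Sublinear-time algorithms.}
Yoshida \cite{Yos11} showed that the basic LP governs constant-query algorithms on bounded-degree instances. The algorithms beyond the LP that we know of concern binary constraints. Goldreich and Ron \cite{GR99} test bipartiteness with about $\sqrt n$ random walks. Fei and Rubinfeld \cite{FR26} sharpen their analysis by building an SDP solution out of walk distributions. Tolerant testers for Max-CUT were given under expansion or clusterability assumptions in \cite{PY23,JK24}. Yoshida \cite{Yos26} gives tolerant testers for bipartiteness and Unique Games without such assumptions. For Max-CUT, every fixed tolerance requires $n^{1/2+\Omega(1)}$ queries \cite{CKKMP18}, so some dependence of $\eps$ on $\delta$ is to be expected.

\paragraph*{Approximation resistance.}
Austrin and Khot \cite{AK13} characterized resistance for even $k$-partite CSPs through conditions on moments, and our rounding argument follows their ideas and those of \cite{KTW14}. Rounding can be intricate even for simple predicates. For instance, the known schemes for presidential type predicates \cite{Pot19,HP20} are polynomials of high degree in the first and second moments. These predicates are odd, so Theorem~\ref{thm:main} applies to all those shown to be approximable there.

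\section{Technical overview}

The proof has three parts: a weakening of the basic SDP, a rounding theorem for it, and a sublinear-time algorithm that solves it.

\paragraph*{A weaker relaxation.}
The basic SDP asks for a local distribution on each constraint, such that the second moments are the entries of a positive semidefinite matrix with unit diagonal. We ask only that they be close to the entries of a matrix $Y$ whose factorization norm $\gamma_2(Y)$ is at most a large constant $K$. Grothendieck's inequality writes such a matrix as an average of bounded rank-one matrices. Any polynomial in the moments can therefore be realized by actual assignments, after scaling by a constant. This is all that the criterion of \cite{KTW14} needs.

The order of the constants matters. On graphs of degree $\Delta$, every bounded function on the edges extends to a matrix with $\gamma_2$ norm at most $\sqrt\Delta$. Reducing an instance to degree $\Delta$ also changes its value by about $1/\sqrt\Delta$. So $K$ must be independent of $\Delta$.

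\paragraph*{Finding a correlated matrix.}
The main step takes a signed walk matrix $W$ with $\ip{x}{Wx}\ge\gamma$ for an unknown assignment $x$. It produces a matrix of bounded $\gamma_2$ norm that is correlated with $W$. As in \cite{ABS15,OS19,HST20}, the starting point is that the rows of $W^t$ cannot decay quickly for $\Omega(\log n)$ steps. The difficulty is that a tiny, highly satisfiable region can dominate all the rows. Removing such regions one at a time would take too many adaptive stages.

We instead run one power iteration in which every vertex has a budget, and damp each vertex as it spends that budget. The damping factors are defined by a rejection sampler that makes a constant number of recursive calls per level. So $\beta\log n$ levels cost only $n^{O(\beta)}$ calls. The sampler needs transition probabilities of the \emph{unsigned} walk, and estimating these is the only source of the factor $\sqrt n$.

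\paragraph*{Putting them together.}
We solve the relaxation by the Frank--Wolfe method \cite{FW56}, using the step above to find descent directions. The mean square and the correlation of the matrix found do not depend on $\beta$; only its $\gamma_2$ norm does. Hence the number $L$ of iterations is fixed before $\beta$ is chosen. The iterations are nested and together make $n^{O(\beta L)}$ calls. The unsigned walk is the same in all of them, so the factor $\sqrt n$ is paid only once.

\section{Preliminaries}

Fix a non-constant predicate $f$ of arity $k\ge2$. For an ordered tuple $\bi$ of distinct indices, $\hat f(\bi)$ is the Fourier coefficient of the underlying set. A constraint $C$ consists of distinct variables $u_1,\dots,u_k\in V$ and signs $\tau_1,\dots,\tau_k$. An assignment $x$ satisfies it if $f(\tau_1x_{u_1},\dots,\tau_kx_{u_k})=1$. We write $\E_C$ for the average over the constraints. We extend $\val_I$ multilinearly to $[-1,1]^V$, where $|\val_I(x)-\rho|\le\dev(I)$ still holds.

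If $I$ is partite, negating each part independently at random turns any assignment into one of expected value $\rho$. Hence
\begin{equation}\label{eq:partite}
\dev(I)\le 2^k(\val(I)-\rho)\qquad\text{for partite }I.
\end{equation}

\subsection{Models and known streaming bounds}\label{sec:models}
Instances have $m\le\mathrm{poly}(n)$ constraints. In the \emph{query model}, the algorithm knows $n$ and $m$. It may ask for the degree of a variable, for a uniformly random constraint, or for a uniformly random constraint containing a given variable. Arithmetic has unit cost. A \emph{round} is a batch of queries asked together. Counters and reservoir sampling answer one round in one pass, with $O(\log n)$ bits per query.

The basic LP assigns a distribution to each variable and to each constraint, with consistent marginals, and maximizes the average probability of satisfaction.

\begin{theorem}[\cite{FMW26a,FMW26b}]\label{thm:fmw}
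Let $\mathcal F$ be a finite family of $k$-ary predicates over a finite alphabet, and let $\eps>0$.
\begin{enumerate}
\item The LP value can be estimated within $\eps$ using $O(1)$ passes and $O(\log n)$ space.
\item If some instance has LP value $c$ and value $s$, then distinguishing value at least $c-\eps$ from value at most $s+\eps$ requires $pS=\Omega(\sqrt n)$.
\item Suppose that the satisfying assignments of every predicate in $\mathcal F$ support a $2$-wise uniform distribution. Then distinguishing value $1$ from value at most $\inf_I\val(I)+\eps$ requires $pS=\Omega(n)$.
\end{enumerate}
\end{theorem}

\subsection{Vanishing measures and the relaxation}
For a distribution $\nu$ on $\{\pm1\}^k$, let $\zeta(\nu)\in\R^q$ list its moments $\zeta_i=\E y_i$ and $\zeta_{ij}=\zeta_{ji}=\E y_iy_j$, where $q=k(k+1)/2$. Let $\mathcal C(f)$ be the polytope of those $\zeta(\nu)$ with $\nu$ supported on $f^{-1}(1)$.

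For $\zeta\in\R^q$, a tuple $\bi=(i_1,\dots,i_t)$ of distinct indices, and $\chi\in\{\pm1\}^t$, let $\zeta[\bi,\chi]$ be the vector with entries $\chi_j\zeta_{i_j}$ and $\chi_j\chi_l\zeta_{i_ji_l}$ for $j<l$. For a set $\mathcal S$ of $t$-tuples, a probability measure $\Lambda$ on $\R^q$, and a continuous function $\Psi$, put
\[
T_{\mathcal S}(\Lambda,\Psi)=\sum_{\bi\in\mathcal S}\hat f(\bi)\;\E_{\zeta\sim\Lambda}\,\E_{\chi}\big[\chi_1\cdots\chi_t\,\Psi(\zeta[\bi,\chi])\big].
\]
In the unrestricted setting, $\mathcal S$ is \emph{admissible} if it is the set of all $t$-tuples for some $1\le t\le k$. In the partite setting, it is admissible if it consists of a single nonempty tuple.

\begin{definition}[\cite{KTW14}]\label{def:van}
A probability measure $\Lambda$ on $\mathcal C(f)$ is \emph{vanishing} (resp.\ \emph{partite-vanishing}) if $T_{\mathcal S}(\Lambda,\Psi)=0$ for every $\Psi$ and every $\mathcal S$ that is admissible in the unrestricted (resp.\ partite) setting.
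\end{definition}

For $Y:V\times V\to\R$, let $\gamma_2(Y)$ be the minimum of $\max_u\|a_u\|\cdot\max_v\|a'_v\|$ over all representations $Y(u,v)=\ip{a_u}{a'_v}$ in a Hilbert space. This is a norm, it is invariant under transposition, and it bounds every entry. For $b:V\to\R$ and a symmetric $Y$, let $z_C(b,Y)\in\R^q$ have entries $\tau_ib(u_i)$ and $\tau_i\tau_jY(u_i,u_j)$.

\begin{definition}
A \emph{$(K,\alpha)$-solution} consists of a distribution $\nu_C$ on $\{\pm1\}^k$ for each constraint, a function $b:V\to[-K,K]$, and a symmetric $Y$ with $\gamma_2(Y)\le K$, such that $\E_C\|\zeta(\nu_C)-z_C(b,Y)\|_1\le\alpha$. Its \emph{value} is $\E_C\E_{\nu_C}f$.
\end{definition}

\subsection{Standard inequalities}
\begin{theorem}[Grothendieck's inequality, dual form; see \cite{Pis12}]\label{thm:groth}
If $\gamma_2(Y)\le K$, there are random $g,g':V\to[-1,1]$ with $Y(u,v)=2K\,\E[g(u)g'(v)]$ for all $u,v$.
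\end{theorem}

\begin{theorem}[Chernoff bound]\label{thm:chernoff}
Let $X$ be a sum of independent $[0,a]$-valued variables, or a Poisson variable with $a=1$. If $\E X\le A$ and $\eta\le1$, then $\Pr[|X-\E X|\ge\eta A]\le2\exp(-\eta^2A/(3a))$.
\end{theorem}

\section{Reduction to bounded-degree instances}

Call an instance on $N$ variables \emph{$\Delta$-balanced} if every variable lies in at most $\Delta$ constraints and there are $M\ge\Delta N/(8k)$ constraints. We access such an instance by sampling a uniform variable, and by listing the constraints that contain a given variable.

The following is Trevisan's reduction \cite{Tre01}, sampled locally as in \cite{Vel25,FMW26a}. We combine it with sparsification, so that the number of variables stays $O(n)$.

\begin{algo}[Degree reduction, with parameter $D$]\label{alg:red}\leavevmode
\begin{enumerate}
\item Give each variable $u$ the copies $(u,0),\dots,(u,n_u-1)$, where $n_u=1+\lfloor n\deg(u)/(km)\rfloor$. Add isolated variables so that the total is $N=2n$.
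\item For each constraint and each choice of copies of its variables, include the resulting constraint an independent Poisson number of times, with mean $Dn/(m\prod_in_{u_i})$.
\item Delete every constraint that contains a variable of degree more than $\Delta=2kD$. Call the result $I'$.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:red}
For every $\xi\in(0,1)$ there is a $D$ such that, with probability at least $0.9$, the instance $I'$ is $\Delta$-balanced, $\val(I')\ge\val(I)-\xi$, and $\dev(I')\le\dev(I)+\xi$. If $I$ is partite, so is $I'$. With high probability, each round of $Q$ queries to $I'$ can be answered with $O(Q\log n)$ queries to $I$ in $O(1)$ rounds.
\end{theorem}

\begin{proof}
\emph{Correctness.} For an assignment $x$ to the copies, let $\bar x_u$ be its average over the copies of $u$. After Step 2, the number of constraints satisfied by $x$ is Poisson with mean $Dn\val_I(\bar x)$. The total number of constraints is Poisson with mean $Dn$. For large $D$, Theorem~\ref{thm:chernoff} and a union bound put all these $2^N+1$ counts within $\xi Dn/10$ of their means, with probability at least $0.95$.

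The degree of each copy is Poisson with mean at most $kD$. So the expected number of deleted constraints is at most $2ke^{-kD/3}Dn$. For large $D$, Markov's inequality bounds this number by $\xi Dn/10$ with probability at least $0.95$.

On both events, $|\val_{I'}(x)-\val_I(\bar x)|\le\xi$ for all $x$, and $M\ge Dn/2=\Delta N/(8k)$. Every assignment of $I$ occurs as some $\bar x$, so the two inequalities follow. Copies inherit their parts.

\emph{Simulation.} We generate Step 2 lazily and store everything generated. To expose a copy $(u,j)$, draw a Poisson number, with mean $Dn\deg(u)/(mn_u)$, of random constraints containing $u$. Replace $u$ by $(u,j)$ and each other variable by a uniform copy. Discard the constraints that contain a previously exposed copy, and add the stored constraints that contain $(u,j)$. By the independence of the Poisson variables, this has the right conditional distribution. To list the constraints of a variable in $I'$, expose it and, if its degree is at most $\Delta$, expose its neighbors.

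To sample a variable, with probability $1/2$ return $(u,0)$ for a uniform $u$. Otherwise, take a random variable $u$ of a random constraint and a uniform $y\in(0,n\deg(u)/(km)]$. Return $(u,\lceil y\rceil)$ if this copy exists, and an isolated variable if it does not. Each copy is returned with probability $1/(2n)$.
\end{proof}

\section{A correlated matrix from signed random walks}\label{sec:kernel}

In this section, $V$ is a set of $N$ vertices with $d$ outgoing arcs each. Every arc $e=(u\to v)$ is paired with a reverse arc, and a loop may be its own reverse. Each arc has a weight $w(e)\in[-1,1]$, equal to that of its reverse. Let $P$ be the matrix of the random walk, and let $W(u,v)=\frac1d\sum_{e:u\to v}w(e)$. Both matrices are symmetric.

Inner products of functions on $V$ are normalized by $1/N$. We write $\E_e$ for the average over all arcs, $\E_{u\to v}$ for the average over the arcs leaving $u$, and $Y(e)$ for $Y(u,v)$.

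We can list the arcs leaving a vertex. We can also call a sampler $\Sign(e)$, which returns an independent $\pm1$ value with mean $w(e)$. For now, we further assume exact access to the numbers
\[
p_t(u,s)=P^t(u,s)+1/N .
\]
Section~\ref{sec:trans} removes this assumption.

\begin{theorem}\label{thm:kernel}
For every $\gamma\in(0,1)$ there are $\kappa\in(0,\gamma]$ and $A\ge1$ with the following property. For all $\beta\in(0,1/2)$, $\xi\in(0,1)$, and $N\ge N_0(\gamma,\beta,\xi)$, there is a symmetric $Y:V\times V\to\R$ such that:
\begin{enumerate}
\item $\E_eY(e)^2\le2$ and $\gamma_2(Y)\le(2/\xi^2)^{1/(2\beta)}$.
\item $\E_e[w(e)Y(e)]\ge-\xi$. If $\ip{x}{Wx}\ge\gamma$ for some $x\in\{\pm1\}^V$, then $\E_e[w(e)Y(e)]\ge\kappa-\xi$.
\item Every entry of $Y$ has an unbiased estimator of absolute value at most $N^{A\beta}$, computed in at most $N^{A\beta}$ steps. A step calls $\Sign$, or lists the arcs of a vertex, or makes a random choice that depends on at most $d+1$ of the numbers $p_t(u,s)$, $t\le\lceil\log_2N\rceil$.
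\end{enumerate}
\end{theorem}

Set
\[
\theta=1/\lceil4/\gamma\rceil,\qquad J=\theta^{-2},\qquad B=2J,\qquad\iota=\gamma/8,\qquad T=\lceil\beta\log_2N\rceil,
\]
and let $\mu_t(u,s)=p_t(u,s)^{1-\beta}$. Since $p_t(u,s)=\E_{u\to v}p_{t-1}(v,s)$, Jensen's inequality gives
\begin{equation}\label{eq:sub}
\E_{u\to v}\mu_{t-1}(v,s)\le\mu_t(u,s).
\end{equation}
Write $\mu_*=\mu_0(u,u)\in[1,2]$, which does not depend on $u$.

\begin{algo}[Damped power iteration]\label{alg:power}
All calls use fresh randomness. At level $0$:
\begin{itemize}
\item $\Eval_0(u,s)$ returns $\sqrt{\iota/\mu_*}$ if $s=u$, and $0$ otherwise.
\item $\Draw_0(u)$ returns $(u,\sqrt{\iota/\mu_*})$ with probability $\iota$, and otherwise fails.
\end{itemize}
At level $t$, for $1\le t\le T$:
\begin{itemize}
\item $\Child_t(u,s)$: choose each arc $e=(u\to v)$ with probability $\mu_{t-1}(v,s)/(d\mu_t(u,s))$, and return $\Sign(e)\cdot\Eval_{t-1}(v,s)$. With the remaining probability, which is nonnegative by \eqref{eq:sub}, return $0$.
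\item $\Avg_t(u,s)$: return $\frac1{\theta B}\sum_{i=1}^By_i$, where each $y_i$ is a call to $\Child_t(u,s)$.
\item $\Trial_t(u)$: choose a uniform arc $e=(u\to v)$ and call $\Draw_{t-1}(v)$. Fail if it fails. If it returns $(s,y)$, put $y_1=\Sign(e)\,y$ and obtain $y_2,\dots,y_B$ from $\Child_t(u,s)$. With probability $(\sum y_i)^2/(B\sum y_i^2)$, return $(s,\frac1{\theta B}\sum y_i)$. Otherwise fail.
\item $\Draw_t(u)$: run $\Trial_{t'}(u)$ $J$ times for each $t'=1,\dots,t$, in this order. If the first success occurs at level $t$, return its output. Otherwise fail.
\item $\Alive_t(u)$: choose $j$ uniformly from $\{0,\dots,J-1\}$. Run $J$ trials at each level $1,\dots,t-1$, and $j$ trials at level $t$. Return $1$ if all of them fail, and $0$ otherwise.
\item $\Eval_t(u,s)$: return $\Alive_t(u)\cdot\Avg_t(u,s)$.
\end{itemize}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
For $t\ge1$ let $\omega_t(u)=\E\Alive_t(u)$, and let $\Omega_t$ be the diagonal matrix with these entries. Put $\Omega_0=I$. From the definition, $\omega_t(u)$ is nonincreasing in $t$. Define
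\begin{align*}
F_t(u,s)&=\mu_t(u,s)\,\E\Eval_t(u,s),\qquad G_t(u,s)=\mu_t(u,s)\,\E\Avg_t(u,s),\\
\ell_t(u)&=\sum_s\mu_t(u,s)\,\E\big[\Eval_t(u,s)^2\big].
\end{align*}
We call $\ell_t(u)$ the \emph{load}, and put $\bar\ell=\E_u\sum_{t=1}^T\ell_t(u)$. The definitions give $\ell_0(u)=\iota$ and
\begin{equation}\label{eq:rec}
F_0=\sqrt{\iota\mu_*}\,I,\qquad G_t=\theta^{-1}WF_{t-1},\qquad F_t=\Omega_tG_t,\qquad\sum_s\frac{F_t(u,s)^2}{\mu_t(u,s)}\le\ell_t(u).
\end{equation}
The first claim shows that the loads are probabilities of disjoint events.

\begin{claim}\label{clm:draw}
$\Draw_t(u)$ returns $(s,y)$ with probability $\mu_t(u,s)\,y^2\Pr[\Eval_t(u,s)=y]$. Consequently,
\begin{equation}\label{eq:budget}
1-\omega_T(u)\le\sum_{t=1}^T\ell_t(u)\le1\qquad\text{for every }u.
\end{equation}
\end{claim}
\begin{proof}
We use induction on $t$; the case $t=0$ is the definition. By the induction hypothesis, $\Trial_t(u)$ obtains a given pair $(s,y_1)$ with probability
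\[
\frac1d\sum_{e=(u\to v)}\mu_{t-1}(v,s)\,y_1^2\,\Pr[\Sign(e)\Eval_{t-1}(v,s)=y_1]=\mu_t(u,s)\,y_1^2\,\Pr[\Child_t(u,s)=y_1].
\]
So it returns $(s,y)$ with probability
\[
\mu_t(u,s)\;\E\left[y_1^2\cdot\frac{(\sum y_i)^2}{B\sum y_i^2}\cdot\mathbf 1\Big\{\tfrac1{\theta B}\textstyle\sum y_i=y\Big\}\right],
\]
where now all of $y_1,\dots,y_B$ are independent calls to $\Child_t(u,s)$, and $0/0=0$. By symmetry, $y_1^2$ may be replaced by $\frac1B\sum y_i^2$. The probability is therefore $\theta^2\mu_t(u,s)\,y^2\Pr[\Avg_t(u,s)=y]$.

$\Draw_t(u)$ uses the $(j+1)$-th trial at level $t$ exactly when all earlier trials fail. The probabilities of these events sum over $j$ to $J\omega_t(u)$. Since $J\theta^2=1$, the formula follows.

Now run $J$ trials at each of the levels $1,\dots,T$. By the formula, $\ell_t(u)$ is the probability that the first success occurs at level $t$. Thus $\sum_{t=1}^T\ell_t(u)$ is the probability of any success. This lies between $1-\omega_T(u)$ and $1$.
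\end{proof}

The second claim shows that a good assignment forces a constant average load.

\begin{claim}\label{clm:signal}
If $\ip{x}{Wx}\ge\gamma$ for some $x\in\{\pm1\}^V$, then $\bar\ell\ge\gamma/4$.
\end{claim}
\begin{proof}
Suppose that $\bar\ell<\gamma/4$. Define $x_T=x$ and $x_{t-1}=W\Omega_tx_t$, and let $a_t=\ip{x_t}{\Omega_tx_t}^{1/2}$. For $1\le t<T$, we use the symmetry of $W$, Cauchy--Schwarz, and $\Omega_{t+1}\preceq\Omega_{t-1}$ to get
\[
a_t^2=\ip{W\Omega_{t+1}x_{t+1}}{\Omega_tx_t}=\ip{\Omega_{t+1}x_{t+1}}{x_{t-1}}\le a_{t+1}a_{t-1}.
\]
The absolute row and column sums of $W$ are at most $1$. So, by the same argument and \eqref{eq:budget},
\[
a_Ta_{T-1}\ge\ip{\Omega_Tx}{W\Omega_Tx}\ge\gamma-2\,\E_u[1-\omega_T(u)]\ge\gamma/2.
\]
As $a_T\le1$, both $a_{T-1}$ and $a_{T-1}/a_T$ are at least $\gamma/2$. Log-convexity now gives $a_0\ge(\gamma/2)^T$. By \eqref{eq:rec}, $F_T^\top x=\sqrt{\iota\mu_*}\,\theta^{-T}x_0$. Since $\theta\le\gamma/4$,
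\[
\|F_T^\top x\|^2\ge\iota\,4^T\ge\iota N^{2\beta}.
\]
On the other hand, $\sum_up_T(u,s)=2$, so $\sum_u\mu_T(u,s)\le2N^\beta$ by concavity. Cauchy--Schwarz gives
\[
\|F_T^\top x\|^2\le\frac1N\sum_s\Big(\sum_u\mu_T(u,s)\Big)\Big(\sum_u\frac{F_T(u,s)^2}{\mu_T(u,s)}\Big)\le2N^\beta\,\E_u\ell_T(u)\le2N^\beta.
\]
This is a contradiction for large $N$.
\end{proof}

\paragraph*{Correlation.}
Define
\[
Y^0(u,v)=\sum_{t=1}^T\sum_s\frac{F_t(u,s)F_{t-1}(v,s)}{\mu_t(u,s)},\qquad Z=\E_u\sum_{t=1}^T\sum_s\frac{\omega_t(u)G_t(u,s)^2}{\mu_t(u,s)}\ge0 .
\]
By \eqref{eq:rec}, $\E_e[w(e)Y^0(e)]=\theta Z$. We compare $Z$ with $\bar\ell$. Since $\theta^2B=2$, we have $\E[\Avg_t^2]\le(\E\Avg_t)^2+\frac12\E[\Child_t^2]$. Also $\sum_s\mu_t(u,s)\E[\Child_t(u,s)^2]=\E_{u\to v}\ell_{t-1}(v)$. Hence
\[
\ell_t(u)\le\sum_s\frac{\omega_t(u)G_t(u,s)^2}{\mu_t(u,s)}+\frac12\E_{u\to v}\ell_{t-1}(v).
\]
Summing over $t$ and averaging over $u$ gives $\bar\ell\le Z+(\iota+\bar\ell)/2$. Under the hypothesis of Claim~\ref{clm:signal}, it follows that $Z\ge\gamma/16$. We take $\kappa=\theta\gamma/16$.

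\paragraph*{Norms.}
The matrix $Y^0$ may have large $\gamma_2$ norm, so we truncate it. Put $\Theta=(2/\xi^2)^{1/\beta}$ and
\[
Y^1(u,v)=\sum_{t=1}^T\sum_s\frac{F_t(u,s)F_{t-1}(v,s)}{\mu_t(u,s)+\mu_{t-1}(v,s)/\Theta}.
\]
This is the inner product of the functions $F_t(u,s)e^{-y\mu_t(u,s)}$ and $F_{t-1}(v,s)e^{-y\mu_{t-1}(v,s)/\Theta}$ of $(t,s,y)$, where $y$ has Lebesgue measure on $(0,\infty)$. By \eqref{eq:rec} and \eqref{eq:budget}, their squared norms are at most $1/2$ and $\Theta$. So $\gamma_2(Y^1)\le\sqrt\Theta$.

Write $r=\mu_{t-1}(v,s)/\mu_t(u,s)$. For a function $\psi$, let $Y_\psi$ be $Y^0$ with each term multiplied by $\psi(r)$. Cauchy--Schwarz and \eqref{eq:budget} give
\[
Y_\psi(u,v)^2\le(1+\iota)\sum_{t,s}\frac{F_t(u,s)^2}{\mu_t(u,s)}\,r\,\psi(r)^2,
\qquad\text{so}\qquad
\E_{u\to v}Y_\psi(u,v)^2\le2\max_{t,s}\E_{u\to v}[r\psi(r)^2].
\]
The variable $r^{1/(1-\beta)}=p_{t-1}(v,s)/p_t(u,s)$ has mean $1$. So $\E r\le1$ and $\E r^{1+\beta}\le1$, by Jensen's inequality.

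The matrix $Y^1$ corresponds to $\psi(r)=1/(1+r/\Theta)\le1$, and hence $\E_eY^1(e)^2\le2$. The matrix $Y^0-Y^1$ corresponds to a function $0\le\psi(r)\le\min(1,r/\Theta)$. Then $\psi(r)^2\le(r/\Theta)^\beta$, and so
\[
\E_e(Y^0(e)-Y^1(e))^2\le2\Theta^{-\beta}=\xi^2.
\]
Therefore $Y^1$ satisfies Items 1 and 2. So does its symmetrization $Y$, since $w$ is invariant under reversal.

\paragraph*{Cost.}
If $c_t$ bounds the number of steps of every procedure at level $t$, then we may take $c_t=O(JB)\sum_{t'<t}c_{t'}$. Thus $c_T=O(JB)^T=N^{O_\gamma(\beta)}$. Also $|\Eval_t|\le\theta^{-t}$.

To estimate the $t$-th term of $Y^1(u,v)$, take a random walk $u=u_0,\dots,u_t=s$ along arcs $e_1,\dots,e_t$. Toss a $\{0,1\}$-valued coin $X$ with mean $r/(\Theta+r)$, and return
\[
\Big(\sqrt{\iota\mu_*}\,\theta^{-t}\prod_{j=0}^{t-1}\Alive_{t-j}(u_j)\,\Sign(e_{j+1})\Big)\cdot\Theta X\cdot\Eval_{t-1}(v,s).
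\]
By \eqref{eq:rec}, the first factor, multiplied by the indicator that the walk ends at $s$, has mean $F_t(u,s)$. Given $s$, the remaining factors have mean $F_{t-1}(v,s)/(\mu_t(u,s)+\mu_{t-1}(v,s)/\Theta)$. The estimator is thus unbiased. The sum over $t$ is bounded by $T\Theta\theta^{-2T}$, which is $N^{O_\gamma(\beta)}$ for large $N$. This proves Item 3.
\end{proof}

\subsection{Estimating the transition probabilities}\label{sec:trans}
The next lemma is the bidirectional estimator of Banerjee and Lofgren \cite{BL15}. We include the short proof.

\begin{lemma}\label{lem:trans}
For $t=O(\log N)$ and $\eta\in(0,1)$, the number $p_t(u,s)$ can be estimated within a factor $1\pm\eta$, with probability at least $1-N^{-2}$, in time $\tilde O(d\sqrt N/\eta^2)$ and $O(\log N)$ rounds.
\end{lemma}
\begin{proof}
Let $y_0$ be the indicator of $s$. Split $y_j=h_j+l_j$, where $h_j$ keeps the entries larger than $N^{-1/2}$, and put $y_{j+1}=Ph_j$. The entries of $y_j$ are nonnegative and sum to at most $1$. So $h_j$ has at most $\sqrt N$ nonzero entries, and we compute all these vectors explicitly.

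We have $P^ty_0=y_t+\sum_{j<t}P^{t-j}l_j$. For a random walk $u_0,\dots,u_t$ from $u$, the variable $\sum_{j<t}l_j(u_{t-j})$ therefore has mean $P^t(u,s)-y_t(u)$. It lies in $[0,tN^{-1/2}]$. As $p_t(u,s)\ge1/N$, Theorem~\ref{thm:chernoff} shows that $O(t\sqrt N\log N/\eta^2)$ walks estimate its mean within $\eta\,p_t(u,s)$.
\end{proof}

The numbers $p_t$ enter our procedures only through the choice of arc in $\Child$ and through the coin $X$. Suppose that we use estimates within a factor $1\pm\eta$, and multiply the arc probabilities by $1-3\eta$ to keep their sum at most $1$. Then each such choice changes by $O(\eta)$ in total variation distance.

\section{Solving the relaxation on bounded-degree instances}

\begin{theorem}\label{thm:solve}
For all $\alpha,\delta\in(0,1)$ there is a constant $K=K(k,\alpha,\delta)$ with the following property. For every $\Delta$ and $c\in[0,1]$, there is an algorithm on $\Delta$-balanced instances that runs in time $O(N^{1/2+\delta})$ and $O(N^\delta)$ rounds. With probability at least $0.9$, it accepts if $\val(I)\ge c$, and it rejects if $I$ has no $(K,\alpha)$-solution of value at least $c-\alpha$.
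\end{theorem}

We may assume that $N$ is large. Give each variable $\Delta$ slots, holding the constraints that contain it. If $C$ contains $u$ in position $i$, its slot yields the $k-1$ arcs $(C,i,j)$ from $u_i$ to $u_j$, for $j\ne i$. An empty slot yields $k-1$ loops of weight $0$. This defines a graph as in Section~\ref{sec:kernel}, with $d=\Delta(k-1)$.

Let $H(y)=y^2/2$ for $|y|\le1$, and $H(y)=|y|-1/2$ otherwise. Put $\lambda=(\alpha/k^2)^2$, and for $z\in\R^q$ define
\[
\varphi(z)=\min_\nu\Big\{\sum_{a=1}^qH(z_a-\zeta_a(\nu))+\lambda(1-\E_\nu f)\Big\}.
\]
This is the infimal convolution of $\sum_aH(z_a)$ with a convex function. So $\varphi$ is convex and differentiable, and $\nabla\varphi$ is $1$-Lipschitz with values in $[-1,1]^q$.

For families $z=(z_C)$ of vectors, let $\Phi(z)=\E_C\varphi(z_C)$ and $\ip{z}{z'}=\E_C\ip{z_C}{z'_C}$. Set $\gamma=\lambda\alpha/(120k^2)$, take $\kappa$ from Theorem~\ref{thm:kernel}, and put
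\[
R=1/\kappa,\qquad\xi=\gamma\kappa,\qquad h=\gamma\kappa^2,\qquad L=\lceil h^{-1}\ln(1/\gamma)\rceil .
\]
These constants depend only on $k$ and $\alpha$. We choose $\beta$ in the proof.

The algorithm never stores $z$. Each iterate is a deterministic object, represented by a procedure that estimates its coordinates.

\begin{algo}[Solving the relaxation]\label{alg:fw}
Start with $z=0$ and repeat Steps 1--3 $L$ times.
\begin{enumerate}
\item Let $\hat z_C$ be an estimator with $\E\|\hat z_C-z_C\|_2^2\le\xi^2$. Define $\bar r_C=\E[-\nabla\varphi(\hat z_C)]$.
\item Define $w(C,i,j)=\tau_i\tau_j\bar r_{C,ij}$, and let $Y$ be the matrix of Theorem~\ref{thm:kernel} for these weights. Define $g(u)=\frac1\Delta\sum\tau_i\bar r_{C,i}$, where the sum is over all $(C,i)$ such that $C$ contains $u$ in position $i$.
\item Put $z^+=z(Rg,RY)$, and replace $z$ by $(1-h)z+hz^+$.
\end{enumerate}
Estimate $\Phi(z)$ within $\lambda\alpha/4$, and accept if the estimate is at most $\lambda(1-c)+\lambda\alpha/2$.
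\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
\emph{Cost.} First assume exact access to the numbers $p_t$. One sample of $\hat z_C$ implements $\Sign(C,i,j)$: return a $\pm1$ value whose conditional mean is $-\tau_i\tau_j\partial_{ij}\varphi(\hat z_C)$. Likewise, one random slot and one such sample give a bounded unbiased estimator of $g(u)$.

By Item 3 of Theorem~\ref{thm:kernel} and averaging, $z^+_C$ can be estimated to any constant mean square error with $N^{O(A\beta)}$ steps and samples of the preceding estimator. Each iterate is a convex combination of $0$ and at most $L$ such families. So its coordinates can be estimated in $N^{O(A\beta L)}$ steps.

The function $\varphi$ is Lipschitz, and the coordinates of $z$ are bounded by a constant. A constant number of random constraints therefore suffices to estimate $\Phi(z)$, with probability $0.95$. A random slot is nonempty with probability at least $1/8$, so such constraints are found in constantly many tries. Choose $\beta=\beta(k,\alpha,\delta)$ so that the total number of steps is at most $Q=N^{\delta/4}$.

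Now replace the exact values by the estimates of Lemma~\ref{lem:trans}, with $\eta$ a small constant multiple of $1/Q$. The two runs can be coupled so that they agree with probability $0.95$. The time is $\tilde O(d^2Q^3\sqrt N)=O(N^{1/2+\delta})$, and there are $O(Q\log N)$ rounds.

\emph{Soundness.} The final iterate is $z(b,Y)$ for some $b$ and $Y$ with $|b|\le K$ and $\gamma_2(Y)\le K$, where
\[
K=R\,(2/\xi^2)^{1/(2\beta)}.
\]
This constant does not depend on $\Delta$. If the estimate is accurate and the algorithm accepts, then $\Phi(z)\le\lambda(1-c+\alpha)\le2\lambda$. Let $\nu_C$ attain the minimum in $\varphi(z_C)$. Then $\E_C\E_{\nu_C}f\ge c-\alpha$. The inequality $H(y)\ge\sqrt\lambda|y|-\lambda/2$ gives
\[
\E_C\|z_C-\zeta(\nu_C)\|_1\le(2+q/2)\sqrt\lambda\le\alpha .
\]
So we have a $(K,\alpha)$-solution of value at least $c-\alpha$.

\emph{Completeness.} Let $\val_I(x)\ge c$ and $z^*=z(x,xx^\top)$. Then $\Phi(z^*)\le\lambda(1-c)$ and $\|z^*\|\le k$. Consider one iteration, and put $r_C=-\nabla\varphi(z_C)$, so that $\|r-\bar r\|\le\xi$. Counting slots and arcs gives
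\[
\ip{\bar r}{z^+-z^*}=\frac{\Delta N}{M}\,\E_u\big[Rg(u)^2-g(u)x_u\big]+\frac{dN}{2M}\Big(R\,\E_e[w(e)Y(e)]-\ip{x}{Wx}\Big).
\]
The two coefficients are at most $8k$ and $4k^2$. The first expectation is at least $-1/(4R)$. For the second term, apply Item 2 of Theorem~\ref{thm:kernel}:
\begin{itemize}
\item If $\ip{x}{Wx}\ge\gamma$, the parenthesis is at least $R(\kappa-\xi)-1=-\gamma$.
\item Otherwise, it is at least $-R\xi-\gamma=-2\gamma$.
\end{itemize}
Thus $\ip{\bar r}{z^+-z^*}\ge-9k^2\gamma$.

By Item 1, $\|z^+\|^2\le kR^2+8k^2R^2$. So $z^+$ and all iterates have norm at most $3kR$. In particular,
\[
\ip{r}{z^+-z^*}\ge-9k^2\gamma-4kR\xi\ge-11k^2\gamma .
\]
Convexity gives $\ip{r}{z^*-z}\ge\Phi(z)-\Phi(z^*)$. By smoothness, the next iterate $z'$ satisfies
\begin{align*}
\Phi(z')-\Phi(z^*)&\le\Phi(z)-\Phi(z^*)-h\ip{r}{z^+-z}+\tfrac12h^2(6kR)^2\\
&\le(1-h)\big(\Phi(z)-\Phi(z^*)\big)+29k^2\gamma h .
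\end{align*}
Initially $\Phi(0)\le\lambda\le1$, as the uniform distribution shows. After $L$ iterations, $\Phi(z)-\Phi(z^*)\le30k^2\gamma=\lambda\alpha/4$. So the algorithm accepts whenever its estimate is accurate.
\end{proof}

\section{Streaming algorithm for arbitrary instances}

It remains to round the relaxation. In the partite setting below, all instances are partite.

\begin{theorem}\label{thm:round}
Suppose that $f$ has no vanishing (resp.\ partite-vanishing) measure. There is an $\alpha>0$ such that for every $K\ge1$ there is an $\eta>0$ with the following property. Every instance that has a $(K,\alpha)$-solution of value at least $1-2\alpha$ satisfies $\dev(I)\ge\eta$.
\end{theorem}

\begin{proof}
Call $\Psi$ a \emph{test} if it is defined on the whole Euclidean space, is bounded by $1$, and is $1$-Lipschitz for the $\ell_1$ norm.

\begin{claim}\label{clm:compact}
There is a $\gamma_0>0$ with the following property. Let $\nu$ be a random distribution on $\{\pm1\}^k$ with $\E\,\E_\nu f\ge1-\gamma_0$, and let $\Lambda$ be the law of $\zeta(\nu)$. Then $|T_{\mathcal S}(\Lambda,\Psi)|\ge\gamma_0$ for some admissible $\mathcal S$ and some test $\Psi$.
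\end{claim}
\begin{proof}
Otherwise, take counterexamples with $\gamma_0\to0$, and pass to a weak limit of the laws of $\nu$. In the limit, $\nu$ is almost surely supported on $f^{-1}(1)$, and $T_{\mathcal S}(\Lambda,\Psi)=0$ for all admissible $\mathcal S$ and all tests. The span of the tests is dense among the continuous functions on a cube. So the limit is a vanishing (resp.\ partite-vanishing) measure, contrary to assumption.
\end{proof}

Put $\alpha=\gamma_0/(4\,k!)$ and consider a solution as in the statement. Apply the claim to $\nu_C$ for a random $C$, obtaining a test $\Psi$ and a set $\mathcal S$ of at most $k!$ tuples of some length $t$. Let $\Lambda'$ be the law of $z_C(b,Y)$. Since $\Psi$ is Lipschitz,
\[
|T_{\mathcal S}(\Lambda',\Psi)|\ge\gamma_0-k!\,\alpha=3\gamma_0/4 .
\]

The measure $\Lambda'$ is supported on $[-K,K]^q$. Approximate $\Psi$ within $\alpha$ on the corresponding cube by a Bernstein polynomial. Its degree and coefficients are bounded in terms of $k,K,\gamma_0$ only. So there are $D_0$ and $\gamma_1>0$, depending only on these parameters, and a monomial
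\[
\Psi_0(\zeta)=\prod_j\zeta_j^{a_j}\prod_{j<l}\zeta_{jl}^{a_{jl}}
\]
of degree at most $D_0$, such that $|T_{\mathcal S}(\Lambda',\Psi_0)|\ge\gamma_1$.

Every index $j$ must occur in $\Psi_0$ an odd number of times, since otherwise the average over $\chi$ is zero. Consequently,
\[
T_{\mathcal S}(\Lambda',\Psi_0)=\E_C\sum_{\bi\in\mathcal S}\hat f(\bi)\prod_j\tau_{i_j}\,b(u_{i_j})^{a_j}\prod_{j<l}Y(u_{i_j},u_{i_l})^{a_{jl}} .
\]
Expand each factor $Y$ by an independent use of Theorem~\ref{thm:groth}, and write $b=2K\cdot(b/2K)$. Then collect the factors belonging to each index $j$. By averaging, there are functions $g_1,\dots,g_t:V\to[-1,1]$ for which
\[
\Gamma=\E_C\sum_{\bi\in\mathcal S}\hat f(\bi)\prod_{j=1}^t\tau_{i_j}\,g_j(u_{i_j})
\qquad\text{satisfies}\qquad|\Gamma|\ge\gamma_1(2K)^{-D_0}.
\]
In the partite setting, $\mathcal S=\{\bi\}$, and we set $g_j$ to zero outside part $i_j$. Then, in either setting, $\Gamma$ equals the same sum taken over all $t$-tuples.

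This means that $\Gamma$ is the coefficient of $y_1\cdots y_t$ in the polynomial
\[
(y_1,\dots,y_t)\mapsto\val_I\Big(\sum_jy_jg_j\Big)-\rho .
\]
The polynomial has degree at most $k$, and is bounded by $\dev(I)$ on $[-1/k,1/k]^t$. All norms on the space of such polynomials are equivalent, so $|\Gamma|\le C_k\dev(I)$ for a constant $C_k$. Take $\eta=\gamma_1(2K)^{-D_0}/C_k$.
\end{proof}

\begin{algo}[Algorithm for arbitrary instances]\label{alg:main}\leavevmode
\begin{enumerate}
\item Take $\alpha$ from Theorem~\ref{thm:round}, then $K=K(k,\alpha,\delta/2)$ from Theorem~\ref{thm:solve}, and then $\eta$ from Theorem~\ref{thm:round}.
\item Put $\xi=\min(\alpha,\eta)/3$, and take $D$ from Theorem~\ref{thm:red}.
\item Count the constraints. Run Algorithm~\ref{alg:fw} with $c=1-\alpha$ on the instance $I'$ of Algorithm~\ref{alg:red}, generating $I'$ lazily.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
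\emph{Correctness.} Take $\eps=2^{-k}\xi$, and condition on the event of Theorem~\ref{thm:red}. If $\val(I)\ge1-\eps$, then $\val(I')\ge1-2\xi\ge c$, so the algorithm accepts with probability $0.9$.

In the other case $\dev(I)\le\xi$, where for $\PGap$ we use \eqref{eq:partite}. Then $\dev(I')\le2\xi<\eta$. By Theorem~\ref{thm:round}, $I'$ has no $(K,\alpha)$-solution of value at least $c-\alpha$. So the algorithm rejects with probability $0.9$. The overall success probability exceeds $2/3$.

\emph{Resources.} Theorems~\ref{thm:red} and~\ref{thm:solve} give time $\tilde O(n^{1/2+\delta/2})$ and $O(n^{\delta/2})$ rounds. Each round is one pass. It suffices to keep real numbers to $O(\log n)$ bits, since they affect only the probabilities of polynomially many random choices and the final estimate. So the space is $O(n^{1/2+\delta})$ bits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
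The hardness statement is from \cite{KTW14}. For the rest, we express $\Pi$ as a gap problem for a finite family $\mathcal F$. For $\Gap$, take the $2^k$ signed versions of $f$. For $\PGap$, take the alphabet $\{\pm1\}^k$ and the predicates
\[
(y^1,\dots,y^k)\mapsto f(\tau_1y^1_1,\dots,\tau_ky^k_k),\qquad\tau\in\{\pm1\}^k.
\]
A partite instance is an instance of this family with the same value. Conversely, splitting each variable into its $k$ coordinates turns an instance of the family into a partite instance with the same value.

Suppose that for some $\eps>0$, every instance of LP value at least $1-2\eps$ has value more than $\rho+\eps$. Then Item 1 of Theorem~\ref{thm:fmw} gives (a). Otherwise, for every $\eps>0$ some instance has LP value at least $1-\eps/2$ and value at most $\rho+\eps/2$. Item 2 then gives the lower bound in (b), and Theorem~\ref{thm:main} gives the upper bound.
\end{proof}

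\begin{proof}[Proof of Corollary~\ref{cor:tri}]
Let $\mathcal F$ be the family for $\PGap$ above. Every instance has value at least $\rho$. The instance $I_0$ that places all $2^k$ predicates on one tuple of variables has value exactly $\rho$. If $f^{-1}(1)$ supports a $t$-wise uniform distribution, then so do the satisfying assignments of every predicate in $\mathcal F$: make the unused coordinates uniform.

If there is a $2$-wise uniform distribution, Item 3 of Theorem~\ref{thm:fmw} gives $e(f)\ge1$. Storing $O(n)$ random constraints gives $e(f)\le1$.

If there is none, then $f$ has no partite-vanishing measure. Indeed, the functions $\Psi=\zeta_1$ and $\Psi=\zeta_{12}$, together with the assumption on $\hat f$, would force the mean of such a measure to be $0$. That mean lies in $\mathcal C(f)$, so it would be the moment vector of a $2$-wise uniform distribution. Hence $e(f)\le1/2$ by Theorem~\ref{thm:main}. If there is a $1$-wise uniform distribution, then $I_0$ has LP value $1$, and Item 2 of Theorem~\ref{thm:fmw} gives $e(f)\ge1/2$.

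Finally, suppose there is no $1$-wise uniform distribution. Then some $a\in\R^k$ has $\sum_ia_iy_i\ge1$ on $f^{-1}(1)$. An LP solution of value close enough to $1$ has biases $b$ with $\E_C\sum_ia_i\tau_ib(u_i)\ge1/2$. So $|\E_C\tau_ib(u_i)|\ge1/(2\|a\|_1)$ for some $i$. The fractional assignment equal to $b$ or $-b$ on part $i$, and to $0$ elsewhere, has value at least $\rho+|\hat f(\{i\})|/(2\|a\|_1)$. Item 1 of Theorem~\ref{thm:fmw} now gives $e(f)=0$.
\end{proof}

\end{document}
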